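\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\nc}{\nleftrightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title{Strict convexity of the surface tension of the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

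\begin{document}
\maketitle

\begin{abstract}
Random lozenge tilings describe Ising interfaces at zero temperature, and the theory of their limit shapes rests on the strict convexity of an explicit surface tension. At positive temperature in dimension three or more, the surface tension is known to be convex, but its strict convexity has been a long-standing question. We prove it in every dimension $d\ge3$, at every positive temperature below the critical one, and in all directions. In particular the Wulff crystal has neither edges nor corners.
\end{abstract}

\section{Introduction}

This paper is about the free energy of an interface in a ferromagnet. On large scales, the surface $S$ separating two phases minimises
\[
\int_S \tau(\vec n_S),
\]
where $\vec n_S$ is its normal and $\tau$ is the surface tension. Much of what one expects from this description requires $\tau$ to be strictly convex. If it is not, a plane can be folded into a zigzag at no cost, so that even a planar wire frame does not determine a limit shape. The equilibrium crystal then has sharp edges, and the expansion around the minimiser which predicts Gaussian fluctuations degenerates.

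For lozenge tilings, Cohn, Kenyon and Propp \cite{CKP} computed the surface tension and deduced the uniqueness of limit shapes from its strict convexity. Laslier \cite{L} constructed domains in which the predicted Gaussian fluctuations occur around any given limit shape without frozen regions, and Huang \cite{H} recently treated a large class of polygons. Tilings are the ground states of tilted interfaces in the three-dimensional Ising model, and interfaces in a magnet are one of the motivating examples in \cite{L}. Our purpose is to establish the strict convexity for the magnet itself.

\medskip

Let us recall what is known. For the Ising model, the existence and convexity of $\tau$ are due to Messager, Miracle-Sol\'e and Ruiz \cite{MMR}. The strict form of the inequality and its geometric meaning are discussed there and by Dobrushin and Shlosman \cite{DS}. In dimension two it follows from the exact solution or from Ornstein--Zernike theory \cite{CIV}. In dimension $d\geq3$, the variational principle was proved by Bodineau \cite{B99} and by Cerf and Pisztora \cite{CP00,CP01}, with methods which neither need nor give strict convexity.

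At low temperature in dimension three there are perturbative results. Horizontal interfaces are rigid \cite{D} and the crystal has facets \cite{MS}. As the temperature goes to zero the crystal tends to a cube, whose rounded corners are related to lozenge tilings \cite{CK}. Very recently, Laslier and Lubetzky \cite{LL} proved that on a torus, for any fixed pair of positive slopes, the interface converges to a Gaussian free field if the temperature is low enough. As far as I know, strict convexity in all directions was not known at any temperature in any dimension $d\ge3$.

The closest results concern height functions. Strict convexity is known for gradient models with uniformly convex potentials \cite{DGI}, for nearest-neighbour convex potentials by Sheffield \cite{S}, and for monotone Lipschitz models by Lammers and Tassy \cite{LT}. The last two works compare two independent surfaces, and we will use Sheffield's cluster swapping. However, they rely on translation-invariant gradient measures and on level sets of the difference of two heights. An Ising interface has overhangs and is surrounded by fluctuating bulk phases, so these tools are not available.

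\subsection{Setting and main result}

Fix $d\ge3$ and an inverse temperature $\beta\in(\beta_c,\infty)$. Write points of $\Z^d$ as $x=(x',x_d)$. For a slope $s\in\R^{d-1}$, let $\eta^s(x)=1$ if $x_d\le s\cdot x'$ and $\eta^s(x)=-1$ otherwise. Let $Z^s_\Lambda$ and $Z^+_\Lambda$ be the partition functions of the nearest-neighbour Ising model in $\Lambda_{N,M}=[-N,N]^{d-1}\times[-M,M]$, with boundary conditions $\eta^s$ and $+1$. The limit
\begin{equation}\label{eq:f}
f(s)=-\lim_{N\to\infty}\frac1{(2N)^{d-1}}\log\frac{Z^s_{\Lambda_{N,M}}}{Z^+_{\Lambda_{N,M}}}
\end{equation}
exists and is the same for all choices of $M\ge(|s|_1+1)(N+1)$, including $M\to\infty$ first. The surface tension $\tau$ is the homogeneous function with $\tau(-s,1)=f(s)$. It is a norm on $\R^d$, invariant under the lattice symmetries. See \cite{MMR,BIV} for these facts.

\begin{theorem}\label{thm:main}
For every $d\ge3$ and every $\beta\in(\beta_c,\infty)$, the function $f$ is strictly convex. Equivalently,
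\[
\tau(v+w)<\tau(v)+\tau(w)\qquad\text{for all linearly independent }v,w\in\R^d .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Under the same assumptions:
\begin{enumerate}
\item The Wulff crystal $\mathcal W=\{x:\ x\cdot v\le\tau(v)\ \forall v\}$ has a $C^1$ boundary.
\item On a bounded domain, $\int f(\nabla h)$ has at most one minimiser among Lipschitz functions with given boundary values.
\item A half-space is the unique minimiser of the surface energy among its compactly supported perturbations of locally finite perimeter.
\end{enumerate}
\end{corollary}

The last item identifies the minimiser in the variational principle of \cite{CP01} for planar boundary conditions of any slope. The theorem is qualitative. We do not prove that $f$ has a non-degenerate Hessian, nor anything about the law of the fluctuations.

\subsection{Outline of the proof and plan}

We fix $s$ and $\delta\ne0$, and estimate in two ways the probability that an interface follows, within distance $K$, a zigzag with slopes $s\pm\delta$ and period of order $K$.

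In Section \ref{sec:construction} we show that such a zigzag costs at most $\frac12(f(s+\delta)+f(s-\delta))+O(K^{-7/5})$ per unit area. The cost of separating two sets is submodular, so we may replace a family of surfaces by its order statistics. Sorting all translates of one coarse-grained interface produces flat interfaces. Sorting two stacks of flat interfaces produces zigzags.

In Sections \ref{sec:crossing} and \ref{sec:conclusion} we show that it costs at least $f(s)+c/K$. Two independent interfaces following opposite zigzags cross along a set of density $1/K$. After a suitable translation, a positive fraction of the crossings are transversal at the microscopic scale. At each of them two swapping clusters of opposite signs almost touch without merging, and this has a fixed cost. Since $7/5>1$, the theorem follows by taking $K$ large.

Section \ref{sec:known} collects the known results and the coarse graining. Appendix \ref{app:giant} proves that the swapping clusters between two opposite phases have a giant component, which is needed to reach the critical temperature.

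\begin{notation}
Constants $c,C>0$ may change from line to line. They may depend on $d,\beta,s,\delta$ and on the cell size $r$ below, but never on the scales $R,K,L,N$. Distances and diameters are in the supremum norm, except in the appendix. An edge is in a set if both of its endpoints are.
\end{notation}

\section{Known results and coarse graining}\label{sec:known}

\subsection{The random-cluster representation}

We refer to \cite{G} for this paragraph. For $\Lambda\subset\Z^d$ with outer boundary $\partial\Lambda$, let $\phi_\Lambda$ be the wired random-cluster measure, with $q=2$ and $p=1-e^{-2\beta}$, on the edges having an endpoint in $\Lambda$. The wiring only enters the weights: \emph{connections always refer to actual open paths}. We use freely the FKG inequality, the Markov property, the comparison of boundary conditions and finite energy. We write $\phi_N$ for the limit of $\phi_{\Lambda_{N,M}}$ as $M\to\infty$. It is invariant under vertical translations.

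Let $\partial^\pm=\{x\in\partial\Lambda:\eta^s(x)=\pm1\}$ and $\Cut=\{\partial^+\nc\partial^-\}$. Then $Z^s_\Lambda/Z^+_\Lambda=\phi_\Lambda(\Cut)$. The Ising model with boundary condition $\eta^s$ is obtained from $\phi_\Lambda(\cdot\mid\Cut)$ by giving the colour $\pm$ to the clusters of $\partial^\pm$ and independent fair colours to the others. To be definite, each vertex carries an independent fair mark, and such a cluster takes the mark of its lexicographically first vertex. We write $\mu^\pm$ for the two pure phases and $m^*>0$ for the spontaneous magnetisation.

A \emph{cell} is a cube $rz+[0,r)^d$ with $z\in\Z^d$. Distances between cells are those between their indices $z$, and two cells are adjacent if they are at distance $1$. For a cell or a set of cells $X$, let $X^j$ be the union of the cells at distance at most $j$ from $X$.

A cell $X$ is \emph{good} if the configuration in $X^1$ has exactly one cluster of diameter at least $r/10$, and this cluster, the \emph{giant} of $X$, crosses each cell of $X^1$. Otherwise $X$ is \emph{bad}. The giants of adjacent good cells intersect.

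\begin{theorem}\label{thm:inputs}
The following hold for $d\ge3$ and $\beta>\beta_c$.
\begin{enumerate}
\item \emph{\cite{P,B05}} The probability that $X$ is good tends to $1$ as $r\to\infty$, uniformly in the boundary condition on $X^2$.
\item \emph{\cite{DGR}} The free and wired measures on $[-n,n]^d$ give probabilities differing by at most $e^{-cn}$ to an edge at the origin. Moreover $\mathrm{Cov}_{\mu^+}(\sigma_0,\sigma_x)\le e^{-c|x|}$.
\item \emph{\cite{P,BIV,CP00}, with the first two items.} We have $\mu^+(\sum_{x\in[-n,n]^d}\sigma_x\le0)\le e^{-cn^{d-1}}$ for large $n$. For every $a$ there is $C_a$ such that, for every weak neighbourhood $\mathcal V$ of the compact set
\[
\{m^*(1-2\cdot 1_U)\,dx:\ U\subset[-1,1]^d,\ \mathrm{Per}(U)\le C_a\},
\]
the measure $n^{-d}\sum_{x\in[-n,n]^d}\sigma_x\delta_{x/n}$ lies outside $\mathcal V$ with $\mu^+$-probability at most $e^{-an^{d-1}}$ for large $n$.
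\end{enumerate}
\end{theorem}

\subsection{The skeleton}

Let $\Lambda$ be a box or an infinite cylinder. A cell $X$ is \emph{outer} if $X^2\not\subset\Lambda$, and outer cells are declared bad. A \emph{chain} is a set of cells connected by steps of length at most $21$.

\begin{lemma}\label{lem:peierls}
If $r$ is large enough, the following holds. Let $\cQ$ be a set of non-outer cells, let $\cP\subset\cQ$ be finite and let $m\ge1$. Let $b$ be the total size of the maximal chains of bad cells of $\cQ$ which meet $\cP$ and have at least $m$ cells. Then
\[
\phi_\Lambda(e^b\mid\text{edges not in }\cQ^2)\le\exp(|\cP|e^{-m}).
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:inputs}(1) applied to a well-separated subset, $k$ given cells are all bad with conditional probability at most $\epsilon^k$, where $\epsilon\to0$ as $r\to\infty$. There are at most $C_d^k$ chains of size $k$ through a given cell. Summing over families of disjoint chains gives the bound $(1+\sum_{k\ge m}(C_de\epsilon)^k)^{|\cP|}$.
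\end{proof}

\begin{definition}
Consider the cells at distance at most $10$ from a bad cell. The \emph{skeleton} $\cI$ is the connected component of this set containing the outer cells. The components of its complement are the \emph{domains}. The \emph{shell} of a domain is the set of its cells adjacent to $\cI$.
\end{definition}

Every cell of $\cI$ is within distance $10$ of a bad cell of $\cI$, which is joined to an outer cell by a chain of bad cells. A bad cell outside $\cI$ is at distance more than $10$ from $\cI$. Domains are a.s.\ finite, in a cylinder by finite energy.

A domain $D$ and its complement are connected, so its shell is connected \cite{T}. The shell consists of good cells. Their giants are therefore connected to each other by open edges in $\cI^2$, and we call the cluster containing them the \emph{cluster of $D$}. If an open path of diameter at least $r/10$ visits a shell cell, it does so at vertices of the giant of that cell.

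\begin{lemma}\label{lem:stable}
Let $A,B$ be disjoint, non-adjacent unions of cells, with $A$ stable under downward translations and $B$ under upward ones. Suppose that $A\nc B$ in $\omega$, and that $\tilde\omega=\omega$ on the edges in $\cI(\omega)^2$. Then $A\nc B$ in $\tilde\omega$, and $\cI(\tilde\omega)\supset\cI(\omega)$.
\end{lemma}
\begin{proof}
The bad cells of $\cI(\omega)$ stay bad, which gives the inclusion. Suppose that $\tilde\omega$ has a path from $A$ to $B$. Each of its passages through a domain of $\omega$ can be rerouted through the giants of the shell. If it starts in a domain, that domain has a shell cell contained in $A$, found by moving down, and we can start from the giant of this cell instead. The same applies to the end of the path. This gives a path from $A$ to $B$ in $\cI(\omega)^2$, a contradiction.
\end{proof}

\subsection{Two copies}\label{sec:blue}

We use the two-replica representation of \cite{CMR}, which is the Ising form of cluster swapping \cite{S}. Let $\sigma,\sigma'$ be independent Ising configurations, and put $a=(\sigma+\sigma')/2$ and $b=(\sigma-\sigma')/2$. Using independent coins, declare each edge $xy$ with $b_xb_y=1$ to be \emph{blue} with probability $1-e^{-4\beta}$. On a blue cluster $b$ is constant, and we call its value the \emph{sign} of the cluster. In a region where both copies satisfy the Gibbs property, an admissible configuration has weight
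\begin{equation}\label{eq:blue}
(e^{4\beta}-1)^{\#\text{blue edges}}\prod_{xy}e^{2\beta(a_xa_y-|b_xb_y|)} .
\end{equation}
In particular, flipping the sign of a cluster contained in the region preserves the weight.

\begin{proposition}\label{prop:giant}
\begin{enumerate}
\item Under $\mu^+\otimes\mu^+$ or $\mu^-\otimes\mu^-$, the origin is joined to distance $n$ by a blue path with probability at most $Ce^{-cn}$. Under $\mu^+\otimes\mu^-$ the same holds for negative blue paths.
\item Under $\mu^+\otimes\mu^-$, the origin is in an infinite blue cluster with probability $m^*$.
\item Under $\mu^+\otimes\mu^-$, for every $\epsilon>0$, the following has probability tending to $1$ as the size of a cube $Q$ grows. The blue edges in $Q$ have a cluster with at least $(m^*-\epsilon)|Q|$ vertices which is part of an infinite cluster.
\end{enumerate}
\end{proposition}
This proposition is proved in Appendix \ref{app:giant}.

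\section{Construction of the zigzags}\label{sec:construction}

\subsection{The cost of a profile}

A \emph{profile} is a function $u:\Lambda\cup\partial\Lambda\to\{-1,0,1\}$. Its cost is
\[
F_\Lambda(u)=-\log\phi_\Lambda\big(\{u=1\}\nc\{u=-1\}\big)\ge0 .
\]
In the cylinder we write $F_N$, and we only consider profiles equal to $1$ far below and to $-1$ far above. The event then depends on finitely many edges.

The next lemma is a variant of the inequalities of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. We repeat their Markov chain argument because our boundary is wired in the weights but not in the connections.

\begin{lemma}\label{lem:sort}
If $u_{(1)}\ge\dots\ge u_{(n)}$ are the pointwise order statistics of profiles $u_1,\dots,u_n$, then $\sum_jF_N(u_{(j)})\le\sum_jF_N(u_j)$.
\end{lemma}
\begin{proof}
Sorting is a sequence of replacements of a pair by its maximum and minimum. It is therefore enough to prove that $F_\Lambda$ is submodular for finite $\Lambda$.

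Let $A=\{u=1\}$, $B=\{u=-1\}$ and $P_u=\phi_\Lambda(\cdot\mid A\nc B)$. Let $C_A$ and $C_B$ be the sets of vertices connected to $A$ and to $B$. Under $P_u$, given $C_A=W$, the edges not touching $W$ have the same law as under $\phi_\Lambda(\cdot\mid\text{all edges touching $W$ are closed})$. By FKG this law decreases with $W$. The same holds for $C_B$.

Resample alternately $C_B$ given $C_A$, and $C_A$ given $C_B$, starting from $C_A=A$. This chain returns to its starting point in one step with positive probability from any state, so it converges to the law under $P_u$. If $u\le\tilde u$, the two chains can be coupled so that $C_A\subset C_{\tilde A}$ and $C_B\supset C_{\tilde B}$ at all times. Hence $P_u(x\in C_A)$ increases with $u$ and $P_u(x\in C_B)$ decreases.

If $u(x)=0$, then
\[
F_\Lambda(u+1_x)-F_\Lambda(u)=-\log P_u(x\notin C_B),\qquad F_\Lambda(u)-F_\Lambda(u-1_x)=\log P_u(x\notin C_A).
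\]
Both increments decrease with the other coordinates of $u$, which is submodularity.
\end{proof}

\subsection{A coarse description of the interface}

In this section $\Lambda=\Lambda_{L,M}$ with $M=\lceil(|s|_1+1)(L+1)\rceil$, and $P=\phi_\Lambda(\cdot\mid\Cut)$. Let $C^\pm$ be the set of vertices connected to $\partial^\pm$. Let $R$ be a large multiple of $r$, and call \emph{blocks} the cubes $Rz+[0,R)^d$. Let $\cT$ be the set of blocks which meet $\Lambda$ and contain a cell of $\cI$.

A smooth surface would meet about $(L/R)^{d-1}$ blocks, but thin filaments could meet many more. We control them by an iteration modelled on the density estimates for minimal surfaces.

\begin{lemma}\label{lem:blocks}
Let $\alpha=d-5/4$. For $R$ large enough and $L\ge R$, we have $\E_P|\cT|\le CL^{d-1}R^{-\alpha}$.
\end{lemma}
\begin{proof}
Since $\phi_\Lambda(\Cut)\ge e^{-CL^{d-1}}$, Jensen's inequality and Lemma \ref{lem:peierls}, with $\cP$ the cells near the outer ones, give
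\begin{equation}\label{eq:area}
\E_P\,\#\{\text{cells of $\cI$ meeting }\Lambda\}\le CL^{d-1}.
\end{equation}
Put $\alpha_0=1$ and $\alpha_{i+1}=(\alpha_i+1)(d-1)/d$. This sequence increases to $d-1$, so $\alpha_J\ge\alpha$ for some $J$.

Fix a block $V$, let $V_j$ be the concentric cube of side $(2j+1)R$, and assume that $V_{3J+3}\subset\Lambda$. Let $b_i$ be the variable of Lemma \ref{lem:peierls} for $m=\sqrt R$, with $\cQ=\cP$ the cells of $V_{3i+1}$. Chains in $\cI$ reach the boundary, so
\[
b_i\ge c\,\#\{\text{cells of $\cI$ in }V_{3i}\},\qquad\text{and }b_0\ge\kappa_0R\text{ if }V\in\cT,
\]
for a constant $\kappa_0>0$. We now define constants $\kappa_i,\kappa_i'>0$ inductively.

Let $i<J$ and let $Q$ be a concentric cube with $V_{3i+2}\subset Q\subset V_{3i+3}$. Let $S^\pm$ be the set of vertices of $Q$ joined to $\partial^\pm$ by open edges not in $Q$. We say that an \emph{accident} occurs at $(i,Q)$ if
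\[
b_i\ge\kappa_iR^{\alpha_i}\quad\text{and}\quad\min(|S^+|,|S^-|)\le\kappa_i'R^{\alpha_i}.
\]
Condition on the edges not in $Q$, in a way compatible with $\Cut$. Closing the edges in $Q$ at $S^+$, or those at $S^-$, realises $\Cut$. By Lemma \ref{lem:peierls}, the conditional $P$-probability of this accident is thus at most $2\exp((C\kappa_i'-\kappa_i)R^{\alpha_i})$. We choose $\kappa_i'$ so that this is at most $e^{-cR}$.

Suppose that $b_i\ge\kappa_iR^{\alpha_i}$ and that no accident occurs. There are at least $R$ cubes $Q$ with disjoint boundaries, so each of $C^+$ and $C^-$ has at least $v=\kappa_i'R^{\alpha_i+1}$ vertices in $V_{3i+3}$. Split the cells of $V_{3i+3}\setminus\cI$ into two classes, according to whether the cluster of their domain is in $C^+$. The classes are not adjacent, $C^-$ avoids the first, and $C^+$ avoids the second. So either $\cI$ has at least $v/(2r^d)$ cells in $V_{3i+3}$, or both classes do. By the isoperimetric inequality in a cube, in both cases
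\[
\#\{\text{cells of $\cI$ in }V_{3i+3}\}\ge cv^{(d-1)/d}\ge cR^{\alpha_{i+1}}.
\]
This defines $\kappa_{i+1}$. In conclusion, if $V\in\cT$ has no accident, then $V_{3J}$ contains at least $cR^\alpha$ cells of $\cI$.

It remains to count the accidents. If $V\in\cT$, a chain of bad cells outside $V_{3J+1}$ joins an outer cell to a cell within distance $21$ of $V_{3J+1}$. This event does not depend on the edges in $V_{3J}$, and it implies that a block of $V_{3J+2}$ is in $\cT$. Therefore
\[
P(V\in\cT\text{ and $V$ has an accident})\le CRe^{-cR}\sum_{V'\subset V_{3J+2}}P(V'\in\cT).
\]
Summing over $V$, adding the blocks near the boundary and using \eqref{eq:area},
\[
\E_P|\cT|\le C(L/R)^{d-1}+CL^{d-1}R^{-\alpha}+CRe^{-cR}\,\E_P|\cT|.
\]
For large $R$ the last term can be absorbed.
\end{proof}

\begin{corollary}\label{cor:patch}
There is a deterministic profile $u^0$, equal to $\eta^s$ on $\partial\Lambda$, such that
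\[
|\{u^0=0\}|\le CL^{d-1}R^{5/4},\qquad F_\Lambda(u^0)\le-\log\phi_\Lambda(\Cut)+CL^{d-1}R^{-7/4}.
\]
\end{corollary}
\begin{proof}
Define a random profile $u$, equal to $\eta^s$ on $\partial\Lambda$ and to $0$ on the vertices of $\Lambda$ in blocks of $\cT$. Any other vertex lies in a domain. There we put $u=1$ if the cluster of the domain is in $C^+$, and $u=-1$ otherwise. An open path between two domains, or between a domain and $\partial\Lambda$, belongs to the cluster of each of these domains. Hence $\{u=1\}\nc\{u=-1\}$.

The set $\cT$ is connected and contains a fixed boundary block, and $u$ is constant on each connected set of blocks of $\Lambda$ outside $\cT$. So $u$ takes at most $e^{Ct}$ values on the event $|\cT|\le t$. For $t=CL^{d-1}R^{-\alpha}$ this event has probability at least $1/2$, and we let $u^0$ be the most likely of these values. It remains to note that $d-\alpha=5/4$ and $\alpha\ge7/4$.
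\end{proof}

\subsection{Flattening and folding}

For $g:\R^{d-1}\to\R$, let $u[g]$ be the profile equal to $1$ if $x_d\le g(x')-K$, to $-1$ if $x_d\ge g(x')+K$, and to $0$ in between.

\begin{lemma}\label{lem:flat}
For every slope $s$, all large integers $K$ and all $N\ge N_0(K)$,
\[
F_N(u[s\cdot x'])\le\big(f(s)+CK^{-7/5}\big)(2N)^{d-1}.
\]
\end{lemma}
\begin{proof}
Extend $u^0$ by $\eta^s$ to $[-L-1,L+1]^{d-1}\times\Z$, and let $\ell=2L+3$. Translating by the vectors $(y',\lfloor s\cdot y'\rfloor)$ with $y'\in\ell\Z^{d-1}$, we obtain a profile $w$ on $\Z^d$.

To separate $\{w=1\}$ from $\{w=-1\}$ in the cylinder, it is enough to do three things: separate them in each translate of $\Lambda$ contained in the cylinder, close all edges touching the translates cut by its boundary, and close the remaining edges whose endpoints have opposite values. There are $O(L^{d-2})$ edges of the last kind per translate. Fix $L$ large, depending on $R$. By FKG, the comparison of boundary conditions and \eqref{eq:f}, every translate $w'$ of $w$ satisfies
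\begin{equation}\label{eq:patchwork}
F_N(w')\le\big(f(s)+CR^{-7/4}\big)(2N)^{d-1}
\end{equation}
for $N$ large.

Define $h(x')$ by $\#\{t\ge-n:w(x',t)=1\}=n+h(x')$ for large $n$. Up to an error of at most $1$, the function $h(x')-s\cdot x'$ is $\ell$-periodic. The number of zeros of $w$ in a column is also periodic, with average at most $CR^{5/4}$.

Now consider the translates of $w$ by all $(y',k)$ with $y'\in[0,\ell)^{d-1}$ and $|k|\le H$, where $H$ is much larger than $N$. At a point $x$ of the cylinder with $|x_d|\le H-O_{N,L}(1)$, the number of translates equal to $1$ is
\[
\sum_{y'}\big(H-x_d+h(x'-y')\big)=\ell^{d-1}\big(H-x_d+s\cdot x'+c_0+O(1)\big),
\]
where $c_0$ does not depend on $x$. The number equal to $0$ is at most $C\ell^{d-1}R^{5/4}$. At lower points all but $O_{N,L}(1)$ translates equal $1$, and at higher points all but $O_{N,L}(1)$ equal $-1$.

Put $\theta_j=H+c_0-j\ell^{1-d}$. For all but $O_{N,L}(1)$ values of $j$, the $j$-th largest translate therefore equals $1$ below the height $s\cdot x'+\theta_j-CR^{5/4}$, and $-1$ above the height $s\cdot x'+\theta_j+CR^{5/4}$. Choose $R$ of order $K^{4/5}$ with $CR^{5/4}+1\le K$. By vertical translation invariance, each of these sorted profiles costs at least $F_N(u[s\cdot x'])$. We conclude from Lemma \ref{lem:sort} and \eqref{eq:patchwork} by letting $H\to\infty$.
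\end{proof}

From now on we fix $s$ and $\delta\neq0$. Permuting coordinates and replacing $\delta$ by $-\delta$ if needed, we assume that $\delta_1>0$. Put
\[
z(x')=\mathrm{dist}(\delta\cdot x',40K\Z)-10K\in[-10K,10K],\qquad v(x)=x_d-s\cdot x'.
\]

\begin{definition}
Let $A^\pm$ be the union of the cells on which $u[s\cdot x'\pm z]\equiv1$, and $B^\pm$ the union of those on which it is identically $-1$. In the cylinder, $E^\pm$ is the event that $A^\pm\nc B^\pm$ and that all edges at boundary vertices with $|v|\le20K$ are closed.
\end{definition}

On $E^\pm$, the event $\Cut$ holds, $A^\pm\nc\partial^-$ and $B^\pm\nc\partial^+$.

\begin{proposition}\label{prop:lower}
For $K$ large and $N\ge N_0(K)$,
\[
\phi_N(E^+)\phi_N(E^-)\ge\exp\Big(-\big(f(s+\delta)+f(s-\delta)+CK^{-7/5}\big)(2N)^{d-1}\Big).
\]
\end{proposition}
\begin{proof}
Sort the functions $(s\pm\delta)\cdot x'+40Ki$ for $|i|\le H$. Over the base of the cylinder, all but $O_N(1)$ of the sorted functions are alternately of the forms
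\[
s\cdot x'+40Kj-\mathrm{dist}(\delta\cdot x',40K\Z)\quad\text{and}\quad s\cdot x'+40Kj+\mathrm{dist}(\delta\cdot x',40K\Z).
\]
These are integer translates of $s\cdot x'-z$ and $s\cdot x'+z$. The map $g\mapsto u[g]$ commutes with sorting. Letting $H\to\infty$ in Lemma \ref{lem:sort} gives
\[
F_N(u[s\cdot x'+z])+F_N(u[s\cdot x'-z])\le F_N(u[(s+\delta)\cdot x'])+F_N(u[(s-\delta)\cdot x']).
\]
We apply Lemma \ref{lem:flat} to the right-hand side. Closing the boundary edges adds $O(KN^{d-2})$ to the cost.
\end{proof}

\section{Geometry of two crossing interfaces}\label{sec:crossing}

Let $\kappa>0$ be a small constant. A \emph{shift} is a vector $y=(y_1,0,\dots,0,y_d)$ with $y_1,y_d\in r\Z\cap[0,\kappa K]$. Let $\omega$ have law $\phi_N(\cdot\mid E^+)$, and let $\omega'$ be the translate by $y$ of an independent sample from $\phi_N(\cdot\mid E^-)$. Primes refer to objects attached to $\omega'$.

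We colour both configurations to obtain $\sigma,\sigma'$, and draw the blue edges. We also \emph{erase} each edge of $\Z^d$ independently with a small probability $\epsilon_0$. Let $G$ be the set of blue edges which are not erased. We write $\nu_y$ for the law of all these variables.

\subsection{Defects}

Suppose that all cells of $X^2$ are good for both $\omega$ and $\omega'$. In each copy, a vertex of $X^2$ then belongs either to the cluster containing the giants or to a small cluster inside $X^3$. Given the colours of the two giant clusters, the spins and the blue edges in $X^2$ are thus determined by the edges, marks and coins in $X^3$.

\begin{definition}
Such a cell $X$ is \emph{regular} if no edge in $X^2$ is erased and if, for both $\iota\in\{+,-\}$, colouring the giants of $(\omega,\omega')$ by $(\iota,-\iota)$ has the following effects.
\begin{itemize}
\item The blue edges in $X^1$ have a cluster, called \emph{dominant}, with at least $\frac23m^*r^d$ vertices in each cell of $X^1$.
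\item In each cell of $X^1$, fewer than $\frac43m^*r^d$ vertices are joined to distance $r/2$ by a blue path, and all these paths have sign $\iota$.
\end{itemize}
A regular cell is \emph{active} if its two giants actually have opposite colours.
\end{definition}

The dominant clusters of adjacent active cells intersect, and their edges belong to $G$.

For two independent infinite-volume random-cluster configurations, Proposition \ref{prop:giant} and the ergodic theorem show that $X$ is regular with probability close to $1$, if $r$ is large and then $\epsilon_0$ is small. By Theorem \ref{thm:inputs}(2) and a monotone coupling, this is also true uniformly in the boundary conditions on $X^4$. We fix $r$ and $\epsilon_0$ so that Lemma \ref{lem:peierls} holds and the constant $\epsilon$ in the next lemma is small enough in terms of $d$.

A cell is a \emph{defect} in each of three cases: it is bad for $\omega$ and not in $\cI$; it is bad for $\omega'$ and not in $\cI'$; or it is not regular and is at distance more than $10$ from both skeletons.

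\begin{lemma}\label{lem:defects}
For any cells $X,Y$ and any finite set of cells $S$,
\[
\nu_y(X\in\cI,\ Y\in\cI',\ \text{all cells of $S$ are defects})\le\epsilon^{|S|}\,\nu_y(X\in\cI)\,\nu_y(Y\in\cI').
\]
\end{lemma}
\begin{proof}
On this event, $S$ has a subset $S_0$ of defects of the same kind, at mutual distances at least $10$, with $|S_0|\ge c_d|S|$. There are at most $3\cdot2^{|S|}$ choices. We treat the third kind. For the other two, the same argument is applied to one copy only.

Let $\mathcal H$ be the event that $X\in\cI$, $Y\in\cI'$ and the two conditioning events hold whatever the states of the edges in $S_0^4$. It depends only on the other edges. The cells of $S_0$ are at distance more than $10$ from the skeletons, so by Lemma \ref{lem:stable} our event implies $\mathcal H$. Under the unconditioned product measure, given $\mathcal H$, all cells of $S_0$ fail to be regular with probability at most $\epsilon_1^{|S_0|}$, where $\epsilon_1$ is as small as we wish. Finally, the unconditioned probability of $\mathcal H$ is at most $\phi_N(E^+)\phi_N(E^-)\nu_y(X\in\cI)\nu_y(Y\in\cI')$.
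\end{proof}

Taking $X$ and $Y$ to be outer cells shows that connected components of defects have exponential tails. The \emph{hull} of such a component consists of the component and the cells which it separates from infinity. Two hulls are either nested or non-adjacent, so a connected set covered by hulls lies in a single hull.

Let $X$ be a cell of a domain $D$ of $\omega$ which lies in no hull. Then $X$ is joined to the shell of $D$ by good cells. Indeed, otherwise the exterior boundary of its good component would be a connected set of defects surrounding it \cite{T}. So the giant of $X$ belongs to the cluster of $D$. We define the colour of a domain as that of its cluster, and obtain:
\begin{equation}\label{eq:active}
\parbox{0.85\textwidth}{A cell which lies in no hull, is at distance more than $10$ from both skeletons, and has domains of colours $(\iota,-\iota)$ is active. All blue paths of diameter at least $r$ through it have sign $\iota$.}
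\end{equation}

\subsection{Rectangles}

Let $D_\downarrow$ and $D_\uparrow$ be the domains of $\omega$ containing $(0,-C_1N)$ and $(0,C_1N)$, where $C_1$ is a large constant. Define $D'_\downarrow$ and $D'_\uparrow$ in the same way.

\begin{lemma}\label{lem:deep}
Suppose that $|x'|\le0.9N$ and $-C_1N\le x_d\le s\cdot x'+z(x')-K-\rho$. Then $x\in D_\downarrow$ with probability at least $1-Ce^{-c\rho}-Ce^{-cN}$. The analogous statements hold for the other three domains.
\end{lemma}
\begin{proof}
Away from the boundary, $E^+$ does not depend on the edges in $A^+$. By Lemma \ref{lem:peierls}, a cell whose $t$-neighbourhood lies in $A^+$ and in the cylinder belongs to $\cI$ with probability at most $Ce^{-ct}$. Sum this bound along the route which goes vertically from $x$ to height $-C_1N$ and then horizontally to the axis.
\end{proof}

Let $\Col$ be the event that the four domains exist, the lower ones have colour $+$, and the upper ones have colour $-$. The cluster of $D_\downarrow$ meets $A^+$ and that of $D_\uparrow$ meets $B^+$. So these clusters are distinct, and neither is forced to have the wrong colour. Hence
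\begin{equation}\label{eq:col}
\nu_y(\Col)\ge\tfrac1{16}-o(1)\qquad\text{as }N\to\infty.
\end{equation}

A \emph{slice} is a two-dimensional layer of cells, obtained by fixing the indices number $2,\dots,d-1$ to multiples of $5$. In each slice, consider the intervals of $x_1$ on which $z$ decreases from $5K$ to $-5K$, rounded to cells. Over each interval choose a rectangle $\cR$ of cells, of height $O(K)$, which contains all points with $|v|\le20K$. We keep the rectangles in $\{|x'|\le N/2\}$. Their number $n$ is of order $N^{d-1}/K$, and the sets $\cR^1$ are disjoint.

The two \emph{gates} of $\cR$ are the parts of its left and right sides where $|v|\le K$. The rest of its boundary forms an upper and a lower arc. A \emph{crossing} is a lattice path in $\cR^1$ from one gate to the other.

\begin{definition}
The rectangle $\cR$ is \emph{tame} if every hull meeting $\cR^1$ has diameter at most $\sqrt K$, and if the $\kappa K$-neighbourhood of each set below is contained in the indicated domain:
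\[
\begin{array}{llll}
\text{left side, }v\le K: & D_\downarrow,\qquad & \text{left side, }v\ge-K: & D'_\uparrow,\\
\text{right side, }v\le K: & D'_\downarrow, & \text{right side, }v\ge-K: & D_\uparrow,\\
\text{bottom side}: & D_\downarrow, & \text{top side}: & D_\uparrow.
\end{array}
\]
\end{definition}

On the left side the two zigzags are near $v=5K$ and $v=-5K$, and on the right side they are exchanged. So if $\kappa$ is small, Lemmas \ref{lem:defects} and \ref{lem:deep} give, for $N$ large and uniformly in $y$ and $\cR$,
\begin{equation}\label{eq:tame}
\nu_y(\cR\text{ is not tame})\le\gamma(K),\qquad\text{where }\gamma(K)\to0\text{ as }K\to\infty.
\end{equation}

\subsection{Transversality}

A cell is a \emph{witness} if it is within distance $11$ of both skeletons, or if it lies in a hull which is within distance $11$ of both skeletons.

\begin{lemma}\label{lem:topology}
Suppose that $K$ is large, that $\Col$ holds, and that $\cR$ is tame and contains $W$ witnesses. Then $\cR$ has no blue crossing, but it has a crossing with at most $C(W+1)$ edges outside $G$.
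\end{lemma}
\begin{proof}
A crossing travels a distance $\kappa K/2$ within the neighbourhood of the left gate, where the domains have colours $(+,-)$. Since hulls are small, it meets a cell to which \eqref{eq:active} applies. A blue crossing would therefore be positive. Looking at the right gate, it would also be negative. This proves the first claim.

For the second, it is enough to find a path of cells in $\cR$ between the gates with at most $W$ inactive cells. We can then follow the dominant clusters, and bridge each inactive cell with $O(r)$ edges. By planar duality, the minimal number of inactive cells on such a path is at most the maximal number of disjoint paths of inactive cells from the upper arc to the lower arc. So we show that each of these dual paths contains a witness.

Suppose that one does not. For a cell at distance more than $10$ from $\cI$, let $\chi$ be the colour of its domain. Define $\chi'$ from $\cI'$ in the same way. Each of $\chi,\chi'$ is constant on connected sets where it is defined, and at least one is defined at each cell of the path.

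Call \emph{run} a maximal stretch of the path on which both are defined and different. By \eqref{eq:active}, a run lies in a hull. As there is no witness, this hull is at distance more than $11$ from one of the skeletons. Choose such a skeleton, and label the run by the corresponding colour. Label every other cell by the common value of those of $\chi,\chi'$ which are defined there.

Consecutive cells have the same label. At the end of a run, this is because the chosen colour is still defined at the next cell. For two cells outside runs, the first is at distance more than $11$ from one skeleton, so the corresponding colour is defined at both.

By tameness, the endpoint on the upper arc is deep inside $D_\uparrow$ or $D'_\uparrow$. If it belongs to a run, we may choose the corresponding skeleton for that run, so its label is $-$. In the same way the other endpoint has label $+$. These choices are compatible, since a run is too short to contain both endpoints. This is a contradiction.
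\end{proof}

A rectangle has order $K^2$ cells, and each interface occupies order $K$ of them. After a random shift they should have a bounded number of cells in common. The next lemma makes this precise.

\begin{lemma}\label{lem:shift}
For $K$ large and $N\ge N_0(K)$, there are a shift $y$ and a set of at least $3n/4$ rectangles whose total expected number of witnesses under $\nu_y$ is at most $Cn$.
\end{lemma}
\begin{proof}
For a cell $Z$, put
\[
q(Z)=\sum_Xe^{-|X-Z|}\nu_0(X\in\cI),\qquad q'(Z)=\sum_Xe^{-|X-Z|}\nu_0(X\in\cI').
\]
If $Z$ is a witness because of a component of $m$ defects, both skeletons come within distance $m+11$ of $Z$. There are at most $C_d^m$ connected sets of $m$ cells which contain or surround $Z$. Since $\epsilon$ is small, Lemma \ref{lem:defects} gives
\[
\nu_y(Z\text{ is a witness})\le Cq(Z)\,q'(Z-y).
\]
Let $\hat\cR$ be the $\kappa K$-neighbourhood of $\cR$ in its slice. There are at least $cK^2$ shifts. Averaged over them, the expected number of witnesses in $\cR$ is at most
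\begin{equation}\label{eq:average}
\frac C{K^2}\Big(\sum_{Z\in\hat\cR}q(Z)\Big)\Big(\sum_{Z\in\hat\cR}q'(Z)\Big).
\end{equation}

A cell of $\cI$ in $\{|x'|\le0.9N,\ |x_d|\le C_1N\}$ is within distance $10$ of a chain of at least $\sqrt N$ non-outer bad cells. We have $\phi_N(E^\pm)\ge e^{-CN^{d-1}}$ by Proposition \ref{prop:lower}. By Lemma \ref{lem:peierls} and Jensen's inequality, the expected number of such cells is at most $CN^{d-1}$. The same holds for $\cI'$. The sets $\hat\cR$ are disjoint for small $\kappa$, so
\[
\sum_\cR\sum_{Z\in\hat\cR}\big(q(Z)+q'(Z)\big)\le CN^{d-1}\le CKn.
\]
For at least $3n/4$ rectangles, both sums in \eqref{eq:average} are therefore at most $CK$, and \eqref{eq:average} is bounded by a constant. We sum over these rectangles and take the best shift.
\end{proof}

\section{Comparison with the unconditioned measure, conclusion}\label{sec:conclusion}

\begin{proposition}\label{prop:upper}
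There is $c>0$ such that, for $K$ large and $N\ge N_0(K)$,
\[
\phi_N(E^+)\phi_N(E^-)\le\phi_N(\Cut)^2\exp(-cN^{d-1}/K).
\]
\end{proposition}
\begin{proof}
Take $y$ from Lemma \ref{lem:shift}. Define $\P$ like $\nu_y$, but conditioning each copy only on $\Cut$. Under $\P$ the two spin fields are independent, and each satisfies the Gibbs property in its cylinder. For any event $\cG$,
\begin{equation}\label{eq:compare}
\phi_N(E^+)\phi_N(E^-)\,\nu_y(\cG)\le\phi_N(\Cut)^2\,\P(\cG).
\end{equation}
We will find an event which is not rare under $\nu_y$ but is very rare under $\P$. Let
\[
\Omega_0=\{|x'|\le0.6N,\ |v|\le CK\},\qquad\Omega=\{|x'|\le0.7N,\ |v|\le\sqrt N\},
\]
with $C$ such that $\Omega_0$ contains all the sets $\cR^1$. Let $T$ be the set of vertices of the inner boundary of $\Omega$ which are joined to $\Omega_0$ by blue edges in $\Omega$. Let $\cN$ be the event that no blue path joins $\Omega_0$ to the complement of $\Omega$.

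\medskip
\emph{Inserting edges.} Let $e$ be an edge in $\Omega_0$. Under $\P$, given $\cN$, $G$ and the set of all other blue edges, $e$ is blue with probability at least some constant $p_0>0$.

Indeed, if $e$ is not blue, first modify the spins at any endpoint where $b=0$ so that $b\ne0$ there. If the two endpoints have opposite signs, flip the cluster of one of them, which is contained in $\Omega$ by $\cN$. Then make $e$ blue and erased. This map preserves $\cN$, $G$ and the other blue edges, and it has boundedly many preimages. By \eqref{eq:blue}, it multiplies the weight by at least $c\epsilon_0$.

\medskip
\emph{The set $T$ is small.} We claim that $\E_{\nu_y}[|T|1_\Col]=o(N^{d-1})$ for fixed $K$. The lateral boundary of $\Omega$ has $o(N^{d-1})$ vertices. Near a point $x$ of its top, the conditioning events do not depend on the edges within distance $c\sqrt N$. So around $x$, the configurations $\omega,\omega'$ converge to independent samples of the infinite-volume measure.

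By Lemma \ref{lem:deep}, any fixed neighbourhood of $x$ lies in $D_\uparrow\cap D'_\uparrow$ with probability tending to $1$. An open path there belongs to the cluster of the domain unless it is short or stays in a hull, and hulls have exponential tails. On $\Col$, the limiting spins are thus obtained by colouring the infinite clusters $-$, which gives $\mu^-\otimes\mu^-$. By Proposition \ref{prop:giant}(1), $\nu_y(x\in T,\ \Col)\to0$ uniformly in $x$. The bottom is treated in the same way.

\medskip
\emph{The event.} Call a rectangle \emph{short} if it has a crossing with at most $j$ edges outside $G$. For $\eta>0$, let $\cG$ be the event that
\begin{itemize}
\item at least $n/4$ rectangles are short,
\item at most $p_0^jn/8$ rectangles have a blue crossing,
\item $|T|\le\eta N^{d-1}$.
\end{itemize}
By Lemma \ref{lem:shift}, there is a constant $W$, independent of $K$, such that with $\nu_y$-probability at least $0.99$, at least $n/2$ rectangles contain at most $W$ witnesses. We fix $j=C(W+1)$ as in Lemma \ref{lem:topology}. By \eqref{eq:tame}, if $K$ is large then with probability at least $0.99$, at most $p_0^jn/8$ rectangles are not tame. Combining this with Lemma \ref{lem:topology}, \eqref{eq:col} and the bound on $T$, we obtain $\nu_y(\cG)\ge1/50$ for large $N$.

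Now consider $\P$ given $\cN$ and $G$. In each short rectangle choose a crossing with at most $j$ edges outside $G$. These crossings are disjoint. By the insertion property, if there are at least $n/4$ of them, the number which are entirely blue dominates a binomial variable with parameters $\lceil n/4\rceil$ and $p_0^j$. Hence
\[
\P(\cG\cap\cN)\le\exp(-p_0^jn/32).
\]
The event $\cG$ depends only on the edges in $\Omega$. Removing the blue edges from $T$ to the complement of $\Omega$ realises $\cN$, so $\P(\cG)\le e^{C\eta N^{d-1}}\P(\cG\cap\cN)$. Recall that $n\ge cN^{d-1}/K$. Taking $\eta$ to be a small multiple of $1/K$, we conclude by \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:lower} and \ref{prop:upper}, and let $N\to\infty$ using \eqref{eq:f}. For all large $K$ we get
\[
f(s+\delta)+f(s-\delta)-2f(s)\ge cK^{-1}-CK^{-7/5}.
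\]
The right-hand side is positive for $K$ large enough, so $f$ is strictly convex.

Suppose that $\tau(v+w)=\tau(v)+\tau(w)$ with $v,w$ linearly independent. By convexity, $\tau$ is linear on the cone which they span. By lattice symmetry we may assume that $(v+w)_d>0$. The cone then meets $\{x_d=1\}$ along a non-trivial segment, which gives a segment on which $f$ is affine. This is impossible. The converse implication is immediate from $f(s)=\tau(-s,1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\xi\in\partial\mathcal W$ had two distinct outer unit normals $v,w$, they would be linearly independent and $\tau(v+w)\ge\xi\cdot(v+w)=\tau(v)+\tau(w)$. So each boundary point has a unique supporting hyperplane, and a convex body with this property is $C^1$. The second item follows by considering the average of two minimisers.

For the third, let $w$ be the outer unit normal of the half-space and choose $\xi\in\mathcal W$ with $\xi\cdot w=\tau(w)$. Then $\tau(v)>\xi\cdot v$ for every unit vector $v\ne w$. By the divergence theorem, the flux of $\xi$ through the boundary of the set within a large ball is the same for all competitors. A minimiser must therefore have normal $w$ almost everywhere, so it is the half-space.
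\end{proof}

\appendix
\section{Blue clusters between opposite phases}\label{app:giant}

We prove Proposition \ref{prop:giant}. The argument for the last item adapts the minimal section method from the proofs of the Wulff construction \cite{B99,CP00}.

\medskip
\emph{Items 1 and 2.} For two copies in a finite box with $+$ boundary conditions, all cluster signs are independent and fair. The probability of a blue path from $0$ to $x$ is then $\E[b_0b_x]=\frac12\mathrm{Cov}(\sigma_0,\sigma_x)$. Passing to the limit and using Theorem \ref{thm:inputs}(2) gives the bound under $\mu^+\otimes\mu^+$, and by symmetry under $\mu^-\otimes\mu^-$. The set of negative blue edges increases with $\sigma'$, so the bound also holds for negative paths under $\mathbb Q=\mu^+\otimes\mu^-$.

In particular all infinite clusters are positive under $\mathbb Q$. Finite clusters have fair signs, so $m^*=\mathbb Q[b_0]=\mathbb Q(0\leftrightarrow\infty)$.

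\medskip
\emph{Item 3.} Under $\mathbb Q$, the process of positive blue edges is ergodic and invariant under lattice symmetries. It is positively associated, being an increasing function of $\sigma$, $-\sigma'$ and the coins. We write the proof for $Q=[-n,n]^d$; the parity of the side plays no role. Suppose that the conclusion fails with probability at least $\epsilon$ along a sequence of $n$, where we may take $\epsilon$ small.

Let $I$ be the set of vertices of $Q$ in infinite clusters. Its rescaled counting measure converges in probability to $m^*dx$. On the bad event, we can choose a union $S\subset I$ of blue clusters of $Q$ whose density lies between $\epsilon/3$ and $m^*-\epsilon/3$.

We first show that $S$ looks like a set of finite perimeter. It is determined by the blue edges in $Q$ and by its trace on the boundary of $Q$. Remove the blue edges leaving $Q$ and flip $S$, which replaces $\sigma$ by $\sigma-2\cdot1_S$. This map has at most $e^{Cn^{d-1}}$ preimages, and it changes weights by a factor at most $e^{Cn^{d-1}}$. Apply Theorem \ref{thm:inputs}(3) with $a$ large. Since the rescaled $\sigma$ converges to $m^*dx$, every subsequential limit of the rescaled counting measure of $S$ is a.s.\ of the form $m^*1_U\,dx$. Here $U$ has finite perimeter, and both $U$ and its complement in $[-1,1]^d$ have positive volume. Fix a set $U$ in the support of such a limit.

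By De Giorgi's theorem \cite{M}, there is an interior point at which the blow-ups of $U$ converge to a half-space $\{x\cdot w<0\}$, with $|w|=1$. Take this point as the origin. Let $\theta>0$ be small, depending only on $w$, and let $\eta>0$. For $\rho$ small enough, consider the Euclidean ball of radius $\ell=\rho n$. With probability bounded below along a subsequence:
\begin{itemize}
\item at most $\eta\ell^d$ vertices of the half-ball $\{x\cdot w>0\}$ belong to $S$;
\item at most $\eta\ell^d$ vertices of the half-ball $\{x\cdot w<0\}$ are outside $S$ and in blue clusters of diameter at least $\sqrt n$.
\end{itemize}
Choose a layer of thickness $1$ in $\{0<x\cdot w<\theta\ell\}$ with at most $C\eta\ell^{d-1}/\theta$ vertices of the first kind. Choose one in $\{-\theta\ell<x\cdot w<0\}$ with as few vertices of the second kind. Remove all blue edges at these vertices. No blue path in the ball now crosses the slab $\{|x\cdot w|\le\theta\ell\}$, since paths in $S$ are stopped by one layer and the others by the other layer.

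The removed edges form a small fraction of the edges at two layers. The number of preimages and the change of weight are thus at most $\exp(o_\eta(1)\ell^{d-1})$, where $o_\eta(1)\to0$ as $\eta\to0$. Therefore
\begin{equation}\label{eq:wall}
\mathbb Q(\text{no positive blue path in the ball crosses the slab})\ge\exp(-o_\eta(1)\ell^{d-1}).
\end{equation}

The images of $w$ under lattice symmetries span $\R^d$. Choose a basis $w_1,\dots,w_d$ among them. We take $\theta$ so small that the parallelepiped $\{|x\cdot w_i|\le5\theta\ell\ \forall i\}$ lies in the ball of radius $\ell/4$. Place $2d$ images of the event in \eqref{eq:wall}, with normals $w_i$, at lattice points nearest to $\pm3\theta\ell w_i$. By positive association, they all occur with probability at least $\exp(-o_\eta(1)\ell^{d-1})$.

On their intersection, a cube of side $c\theta\ell$ around the origin meets only finite blue clusters. This last event is invariant under flipping these clusters. Given it, the sum of $b$ over the cube is therefore at most $0$ with probability at least $1/2$. In that case $\sum\sigma\le0$ or $\sum\sigma'\ge0$ on the cube. By Theorem \ref{thm:inputs}(3), this has probability at most $2\exp(-c(\theta\ell)^{d-1})$, a contradiction for small $\eta$. \qed

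\begin{thebibliography}{99}
\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om, J. Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29 (2006).
\bibitem{B99} T. Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{B05} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005).
\bibitem{BIV} T. Bodineau, D. Ioffe, Y. Velenik. Rigorous probabilistic analysis of equilibrium crystal shapes. \emph{J. Math. Phys.} 41 (2000).
\bibitem{CIV} M. Campanino, D. Ioffe, Y. Velenik. Ornstein--Zernike theory for finite range Ising models above $T_c$. \emph{Probab. Theory Related Fields} 125 (2003).
\bibitem{CK} R. Cerf, R. Kenyon. The low-temperature expansion of the Wulff crystal in the 3D Ising model. \emph{Comm. Math. Phys.} 222 (2001).
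\bibitem{CP00} R. Cerf, \'A. Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28 (2000).
\bibitem{CP01} R. Cerf, \'A. Pisztora. Phase coexistence in Ising, Potts and percolation models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37 (2001).
\bibitem{CMR} L. Chayes, J. Machta, O. Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93 (1998).
\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{DGI} J.-D. Deuschel, G. Giacomin, D. Ioffe. Large deviations and concentration properties for $\nabla\varphi$ interface models. \emph{Probab. Theory Related Fields} 117 (2000).
\bibitem{D} R. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).
\bibitem{DS} R. Dobrushin, S. Shlosman. Thermodynamic inequalities for the surface tension and the geometry of the Wulff construction. In \emph{Ideas and Methods in Quantum and Statistical Physics}, Cambridge University Press, 1992.
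\bibitem{DGR} H. Duminil-Copin, S. Goswami, A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{G} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{H} J. Huang. Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789.
\bibitem{LT} P. Lammers, M. Tassy. Macroscopic behavior of Lipschitz random surfaces. \emph{Probab. Math. Phys.} 5 (2024).
\bibitem{L} B. Laslier. Central limit theorem for lozenge tilings with curved limit shape. arXiv:2102.05544.
\bibitem{LL} B. Laslier, E. Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem{M} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem{MMR} A. Messager, S. Miracle-Sol\'e, J. Ruiz. Convexity properties of the surface tension and equilibrium crystals. \emph{J. Stat. Phys.} 67 (1992).
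\bibitem{MS} S. Miracle-Sol\'e. Surface tension, step free energy, and facets in the equilibrium crystal. \emph{J. Stat. Phys.} 79 (1995).
\bibitem{P} \'A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{S} S. Sheffield. \emph{Random Surfaces}. Ast\'erisque 304 (2005).
\bibitem{T} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\end{thebibliography}

\end{document}
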